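\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{definition}
\newtheorem{ex}{Example}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\sla}{\mathsf{s}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Large deviations for eigenvalues of unitary matrix products}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $A,B$ be unitary $n\times n$ matrices with given eigenvalues and uniformly random relative position. We prove that the spectral distribution of $AB$ satisfies a large deviation principle at speed $n^2$, for arbitrary limiting spectra of $A$ and $B$. The rate function is convex in the eigenvalue angles and comes from a variational problem on a triangle.

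The proof rests on an exact description of the eigenvalues of $AB$ by ``folded hives'', which are triangular arrays subject to local linear inequalities.
\end{abstract}

\section{Introduction}

The \emph{unitary eigenvalue problem} is to describe the eigenvalues of $AB$ when $A$ and $B$ are unitary matrices with given eigenvalues. It is the compact form of the Deligne-Simpson problem on a $3$-holed sphere. Over $\GL_n(\C)$, Kenyon and Ovenhouse \cite{KO} parameterize solutions by edge weights on a honeycomb. For unitary matrices the possible eigenvalues form a polytope, found by Agnihotri and Woodward \cite{AW} and Belkale \cite{Bel}.

We ask how the solutions are distributed over this polytope when $n$ is large. For a random relative position of $A$ and $B$, the spectrum of $AB$ is typically close to the free multiplicative convolution of their spectra \cite{Voi}. We find the exponential order of the probability of every other spectrum.

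Let $\A$ be the set of nonincreasing functions $\alpha:(0,1)\to\R$ with mean zero and $\sup\alpha-\inf\alpha\le1$. It is convex, and compact in the $L^1$ metric. Each probability measure on the circle is the law of $e^{2\pi i\alpha(u)}$ for exactly one $\alpha\in\A$: lift its quantile function to $\R$ and translate the argument until the mean is zero. This correspondence is a homeomorphism. The \emph{spectrum} of a unitary matrix is its eigenvalue distribution, viewed as a point of $\A$. Put
\[ E(\alpha)=\frac12\iint\log|e^{2\pi i\alpha(u)}-e^{2\pi i\alpha(u')}|\,du\,du',\qquad c_0=\frac12\log2\pi-\frac34 .\]
Since $\log\sin$ is strictly concave, so is $E$ where it is finite. Random points of a compact metric space satisfy a \emph{large deviation principle} (LDP) with rate $I$ if, for each point $\gamma$, the $\limsup$ and $\liminf$ of $n^{-2}\log\mathbb P(\text{distance to }\gamma<r)$ both tend to $-I(\gamma)$ as $r\to0$.

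Our main result is the following. In it $S:\A^3\to[-\infty,\infty)$ is a concave function, defined in Section \ref{profiles} by maximizing the integral of a surface tension.

\begin{thm}\label{main}
Let $A_n,B_n\in\mathrm U(n)$ have spectra converging to $\alpha,\beta\in\A$, and let $U_n$ be Haar distributed. The spectrum of $A_nU_nB_nU_n^{-1}$ satisfies an LDP with a convex rate function $I_{\alpha,\beta}$ depending only on $\alpha$ and $\beta$. If $E(\alpha)$ and $E(\beta)$ are finite, then
\[ I_{\alpha,\beta}(\gamma)=E(\alpha)+E(\beta)-E(\gamma)-S(\alpha,\beta,\gamma)-c_0 .\]
\end{thm}

In the finite case the free multiplicative convolution is therefore the unique maximizer of the strictly concave function $E+S(\alpha,\beta,\cdot)$. An LDP for any fixed number of factors also follows (Section \ref{lastscn}). We deduce Theorem \ref{main} from a symmetric statement.

\begin{thm}\label{joint}
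Let $A,B$ be independent and Haar distributed in $\SU(n)$. The spectra of $A,B,AB$ satisfy an LDP on $\A^3$ with rate
$-c_0-S(\alpha,\beta,\gamma)-E(\alpha)-E(\beta)-E(\gamma)$.
\end{thm}

For \emph{sums} of Hermitian matrices, Belinschi, Guionnet and Huang \cite{BGH} proved a large deviation upper bound and a partial lower bound. Narayanan and Sheffield \cite{NS} proved a full LDP under regularity assumptions on the two spectra, using the hives of Knutson and Tao \cite{KT}. To our knowledge no LDP was known for unitary products. Fran\c cois and Tarrago \cite{FT} wrote the density of the eigenvalues of $AB$ as a sum of volumes of polytopes indexed by tilings. This density is a limit of $\SU(n)$ fusion coefficients \cite{Def}, and Fei \cite{Fei} recently obtained polytopes for those coefficients from theta bases.

We therefore claim no priority for the existence of a polytope. What we need is one whose inequalities are local and translation invariant, and we construct it directly. The idea is to fold the cycle of eigenvalues, listing them in the order $1,n,2,n-1,\dots$. The resulting arrays are versions of the shuffle tableaux of Nguyen and Pylyavskyy \cite{NP}, which are related to Speyer's skeps \cite{LN}. Closing the fold costs one linear inequality at one end and a shortest path condition at the other. A potential makes the latter local. We then prove a variational principle in the manner of \cite{CKP,NS}. We do not know a closed formula for the surface tension.

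\subsection{Organization}
Section \ref{hivescn} defines folded hives and states that they count fusion coefficients. This is proved in Sections \ref{leadscn} and \ref{bracketscn}. Section \ref{tensionscn} constructs the surface tension and the function $S$. Theorems \ref{main} and \ref{joint} are proved in Section \ref{ldpscn}.

\section{Folded hives}\label{hivescn}

Assume $n\ge4$. A vector $\lambda\in\R^n$ has \emph{level $\ell$} if $\lambda_1\ge\dots\ge\lambda_n\ge\lambda_1-\ell$. Write $|\lambda|=\sum\lambda_i$.

\subsection{Definition}
Take real numbers $h_k(j)$, $0\le j\le k\le n$, with $h_0(0)=0$, and put $h_k(j)=h_k(k)$ for $j>k$. We call $k$ the row and $j$ the column. Define
\begin{align*}
z_k(j)&=h_k(j)-h_{k-1}(j), & \kappa_k(j)&=h_k(j)-h_k(j-1),\\
x_{kj}&=z_k(j)-z_k(j-1), & \delta_k(j)&=z_{k-1}(j-1)-z_{k+1}(j).
\end{align*}
Thus $\kappa_k(j)=\sum_{i\le k}x_{ij}$. The numbers $\delta_k(j)$ are used only for $2\le k\le n-1$.

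Consider the network with vertices $(k,j)$, $1\le k\le n$, $0\le j\le n$, and these edges out of $(k,j-1)$:
\begin{itemize}
\item an \emph{east} edge to $(k,j)$, of cost $x_{kj}$;
\item a \emph{southeast} edge to $(k+1,j)$, of cost $0$, if $k<n$;
\item a \emph{north} edge to $(k-1,j-1)$, of cost $\delta_k(j)$, if $2\le k\le n-1$.
\end{itemize}
Let $\vartheta$ be the least cost of a path from $(n-1,0)$ to column $n$. We call $h$ a \emph{folded hive of level $\ell$} if
\begin{gather}
x_{kj}\ge0,\qquad \delta_k(j)\ge0,\label{H1}\\
\kappa_{k-1}(j)\ge\kappa_k(j+1),\qquad \kappa_{k-1}(j)+\delta_k(j)\ge\kappa_{k+1}(j+1),\label{H2}\\
h_2(1)\le\ell,\qquad \vartheta+z_{n-1}(0)+z_n(0)\ge0.\label{H3}
\end{gather}
These are linear inequalities, the last being one inequality for each path. The \emph{boundary} $(\lambda,\mu,\nu)$ of $h$ is given by $\mu_j=\kappa_n(j)$ and
\[ (z_k(0),z_k(k))=\begin{cases}(\lambda_i,\ \nu_i)&k=2i-1,\\ (-\nu_{n+1-i},\ -\lambda_{n+1-i})&k=2i.\end{cases}\]

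Label the rows by $1,n,2,n-1,\dots$. The row labelled $i$ has sum $\nu_i-\lambda_i$ in the matrix $x$; write $w_k$ for the sum of row $k$. The pairs of rows with cyclically consecutive labels $(i,i+1)$ are
\[ \{1,2\},\qquad \{k-1,k+1\}\quad(2\le k\le n-1),\qquad \{n-1,n\}.\]
Let $o_1,\dots,o_n$ be the corresponding numbers $\nu_{i+1}-\lambda_i$, where $\nu_{n+1}=\nu_1-\ell$. Then $\sum o_k=|\mu|-\ell$ and
\begin{equation}\label{delta}
\delta_k(j)=\sum_{i<j}x_{k-1,i}+\sum_{i>j}x_{k+1,i}-o_k .
\end{equation}
The conditions \eqref{H3} become $x_{22}\ge o_1$ and $\vartheta\ge o_n$. We also record that
\begin{equation}\label{ladder}
\sum_{k=2}^{n-1}\delta_k(1)=|\mu|-\mu_1-x_{22}-\sum_{k=2}^{n-1}o_k .
\end{equation}

\begin{lemma}
The boundary vectors of a folded hive of level $\ell$ have level $\ell$.
\end{lemma}
\begin{proof}
For $\lambda$ and $\nu$ we must show that each $o_k$ is at most the sum of either of its two rows. This follows from $\delta_k(1),\delta_k(n)\ge0$, from $x_{22}\le w_1,w_2$, and from $\vartheta\le w_{n-1},w_n$. The vector $\mu$ is nonincreasing by \eqref{H2}. The path going north to $(1,0)$, southeast to $(n,n-1)$ and then east costs $\sum\delta_k(1)+\mu_n$. By \eqref{ladder} this gives $\mu_1-\mu_n\le\ell$.
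\end{proof}

\begin{thm}\label{count}
Let $\lambda,\mu,\nu\in\Z^n$ have integer level $\ell$, with $\mu_n\ge0$ and $|\nu|=|\lambda|+|\mu|$. The $\SU(n)$ fusion coefficient $N_{\lambda\mu}^\nu$ at level $\ell$ is the number of integer folded hives of level $\ell$ with boundary $(\lambda,\mu,\nu)$.
\end{thm}

\begin{ex}
For $\lambda=\mu=(3,2,1,0)$ and $\nu=(4,3,3,2)$, the matrices $x$ are
\[ \begin{pmatrix}1\\1&1\\1&0&0\\0&1&1&0\end{pmatrix},\quad
\begin{pmatrix}1\\1&1\\0&1&0\\1&0&1&0\end{pmatrix},\quad
\begin{pmatrix}1\\2&0\\0&1&0\\0&1&1&0\end{pmatrix},\]
with $h_2(1)=3,3,4$. So the coefficient is $2$ at level $3$, and $3$ at higher levels.
\end{ex}

\subsection{The law of $AB$}
For $\lambda$ of level $\ell$, let $[\lambda]$ be the conjugacy class in $\SU(n)$ with eigenvalues $\exp(2\pi i(\lambda_j-\bar\lambda)/\ell)$, where $\bar\lambda=|\lambda|/n$. Put $\Delta(\lambda)=\prod_{i<j}2\sin(\pi(\lambda_i-\lambda_j)/\ell)$.

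\begin{prop}\label{density}
For almost all $\lambda,\mu$ of level $\ell$ with $\mu_n\ge0$, the following holds. If $A,B$ are independent and uniform in $[\lambda],[\mu]$, then the law of the class of $AB$ is the image under $h\mapsto[\nu]$ of the measure
\[ C_n\frac{\Delta(\nu)}{\Delta(\lambda)\Delta(\mu)}\prod_{j<k}dx_{kj},\qquad C_n=(2\pi/\ell)^{n(n-1)/2}\prod_{k<n}k!,\]
on the folded hives with the given $\lambda$ and $\mu$.
\end{prop}
\begin{proof}
For integer data let $t_\lambda$ and $D(\lambda)$ be the class $[\lambda+\rho]$ and the product $\Delta(\lambda+\rho)$ at level $\ell+n$, where $\rho=(n-1,\dots,0)$. The Verlinde formula \cite{Bea} says that for each irreducible character $\chi$ whose highest weight has level $\ell$,
\[ \sum_\nu N_{\lambda\mu}^\nu D(\nu)\chi(t_\nu)=\frac{D(\lambda)D(\mu)}{D(0)}\,\frac{\chi(t_\lambda)\chi(t_\mu)}{\chi(t_0)} .\]
Multiply our real data by $N$, round to integers, and let $N\to\infty$. By Theorem \ref{count} the left side, divided by $N^{n(n-1)/2}$, is a Riemann sum. Also $D(0)\sim C_nN^{-n(n-1)/2}$. Hence the integral of $\chi$ for the stated measure is $\chi(A)\chi(B)/\chi(1)$, which is the expectation of $\chi(AB)$. Characters determine the law.
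\end{proof}

\section{Leading monomials}\label{leadscn}

Let $v=(v_{kj})$ be an $n\times n$ matrix of indeterminates, with rows $v_k$. For a derivation $D=\sum p_a\,\partial/\partial q_a$ in distinct variables, let $\deg_DF$ be the degree of $e^{sD}F$ in $s$. This is additive on products. It does not increase on taking the coefficient of a monomial in variables which do not occur in $D$. We use
\[ D_k=\sum_jv_{k-1,j}\frac{\partial}{\partial v_{k+1,j}},\qquad e_r=\sum_kv_{kr}\frac{\partial}{\partial v_{k,r+1}} .\]
If $F$ has degree $w_k$ in each row $k$, let $\ord_{kl}F$ be its order of vanishing along $v_k=v_l$. By homogeneity, $w_l-\ord_{kl}F$ is the degree in $s$ after the substitution $v_l\mapsto v_l+sv_k$.

Fix integers $w_k\ge0$ and $o_k$. Let $X(o)$ be the space of polynomials with row degrees $w$ and
\[ \ord_{12}F\ge o_1,\qquad\ord_{k-1,k+1}F\ge o_k,\qquad\ord_{n-1,n}F\ge o_n .\]
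It is a $\GL_n$-module under column operations. Let $X_\mu(o)$ be its space of highest weight vectors of weight $\mu$: these have column degrees $\mu$ and are killed by all $e_r$.

Let $\Gamma$ be the set of nonnegative integer $n\times n$ matrices $x$ with row sums $w$ for which the numbers \eqref{delta} are nonnegative. Let $P_\mu(o)\subset\Gamma$ consist of those with column sums $\mu$ which satisfy \eqref{H2}, $x_{22}\ge o_1$ and $\vartheta\ge o_n$. Note that \eqref{H2} forces $x_{kj}=0$ for $j>k$.

By Feingold and Fredenhagen \cite{FF}, $N_{\lambda\mu}^\nu$ is the dimension of the space of vectors of weight $\nu-\lambda$ in the irreducible module $V_\mu$ which are killed by all $E_{i,i+1}^{\lambda_i-\lambda_{i+1}+1}$ and by $E_{1n}^{\ell-\nu_1+\nu_n+1}$. Here $E_{ij}$ are the matrix units of $\mathfrak{gl}_n$. The polynomials with column degrees $\mu$ killed by all $e_r$ form $V_\mu$ under row operations. With the rows labelled as in Section \ref{hivescn}, that space is $X_\mu(o)$. So Theorem \ref{count} is the equality $\dim X_\mu(o)=|P_\mu(o)|$. This section proves one inequality.

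\begin{lemma}\label{peel}
Let $D=\sum p_a\,\partial/\partial q_a$. Suppose $F$ is homogeneous in $(p_0,q_0)$, and its term of lowest degree in $q_0$ is $p_0^bq_0^{b'}G$. Then $b'\le\deg_DF$ and $\deg_DG\le\deg_DF+b-b'$.
\end{lemma}
\begin{proof}
Write $F=q_0^{b'}F_1$, so that $\deg_DF_1=\deg_DF-b'$. Then $e^{sD}G$ is the value of $e^{sD}F_1$ at $(p_0,q_0)=(1,-s)$.
\end{proof}

\subsection{One column}
Let $F\ne0$ be a polynomial in the columns $\ge j$, homogeneous in column $j$. Write $\xi_i=v_{ij}$ and $\xi'_i=v_{i,j+1}$. Choose an exponent $b$ of $\xi$ in $F$ by minimizing $b_n$, then $b_{n-1}$, and so on. Let $G$ be its coefficient, and put $b_{\le k}=b_1+\dots+b_k$.

For $t=(t_k,\dots,t_n)$ let $I_k(t)$ be the ideal generated by the forms $\sum_{i\ge k}t_iv_{il}$, one for each column $l$ present. Let $\omega_k(F)$ be the largest $c$ with $F\in I_k(t)^c$ for generic $t$. Nonzero constants have $\omega_k=0$.

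\begin{lemma}\label{column}
Suppose $\deg_{D_k}F\le d_k+b_{k+1}$ for the indices $k$ for which $d_k$ is used below.
\begin{enumerate}
\item[(a)] If $\deg_{e_j}F\le c$ and $b'$ is an exponent of $\xi'$ in $G$, then
\[ b'_{\le k}\le c+b_{\le k-1},\qquad b'_{\le k+1}\le c+b_{\le k-1}+d_k .\]
\item[(b)] Take a path from $(k,j-1)$ to $(k',j)$ which ends on first reaching column $j$. Let $C$ be its cost with $b_i,d_i$ in place of $x_{ij},\delta_i(j)$. Then $\omega_{k'}(G)\ge\omega_k(F)-C$.
\item[(c)] The hypothesis on $d_k$ can be replaced by $\deg_{\xi_{k+1}}F\le d_k+b_{k+1}$ in (a). The same holds in (b) if the north edge out of row $k$ is followed by a southeast edge.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $F_n=F$, $F_p=\xi_p^{b_p}\bar F_p$ and $F_{p-1}=\bar F_p|_{\xi_p=0}$. We regard $\bar F_p$ as a function on the subspace where $\xi_i=0$ for $i>p$. Then $\deg_{e_j}\bar F_p\le\deg_{e_j}F$ and $\deg_{D_k}\bar F_{k+1}\le d_k$.

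(a) Let $P\ne0$ be the component of $\bar F_p$ of degree $b'_{\le p}$ in $\xi'_1,\dots,\xi'_p$. It has degree $b_{\le p-1}$ in $\xi$. For $f=\sum_{i\le p}\xi'_i\,\partial/\partial\xi_i$, the representation theory of $\mathfrak{sl}_2$ gives
\[ 0\le\deg_fP=\deg_{e_j}P+b_{\le p-1}-b'_{\le p}.\]
Taking $p=k$ proves the first inequality.

Now take $p=k+1$. Start at a generic point with $\xi_k=\xi_{k+1}=0$. Add $s'\xi'_i$ to $\xi_i$ for $i\le p$, and then add $sv_{k-1}$ to $v_{k+1}$. These operations commute, so $P$ becomes a polynomial in $(s,s')$ of bidegree at most $(d_k,\deg_fP)$. We keep $\xi_{k+1}=0$ by taking $s=-s'\xi'_{k+1}/(\xi_{k-1}+s'\xi'_{k-1})$. On this curve $P$ vanishes at $s'=0$ to order exactly $b_k$. Clearing the denominator gives $b_k\le d_k+\deg_fP$, and hence the second inequality.

(b) The case $k=n$ is immediate. For $k<n$, say that $c$ is \emph{reached at $k$} if $\bar F_{k+1}\in I_k(t)^c$ for generic $t$. Division by $\xi_p$ with $p>k$ does not change this order of vanishing, and restriction does not decrease it. So $\omega_k(F)$ is reached at $k$. Suppose $c$ is reached at $k$, and consider the next edge.

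\emph{East.} Setting $\xi_{k+1}=0$ turns the generator for column $j$ into $t_k\xi_k$. Taking the coefficient of $\xi_k^{b_k}$ gives $\omega_k(G)\ge c-b_k$.

\emph{Southeast.} The generators stay linearly independent at $t_k=0$, so by continuity we may set $t_k=0$. Then setting $\xi_{k+1}=0$ gives $\omega_{k+1}(G)\ge c$.

\emph{North.} We have $e^{sD_k}\bar F_{k+1}=\sum_{i\le d_k}s^iD_k^i\bar F_{k+1}/i!\in I_k(t)^{c-d_k}$. Applying $e^{-sD_k}$ shows that $\bar F_{k+1}\in I_{k-1}(-st_{k+1},t)^{c-d_k}$. So $c-d_k$ is reached at $k-1$.

(c) In (a), add $s$ to $\xi_{k+1}$ instead of adding $sv_{k-1}$ to $v_{k+1}$, and take $s=-s'\xi'_{k+1}$. In (b), use the generator of $I_k(t)$ for column $j$ as a coordinate in place of $\xi_{k+1}$. It occurs in $\bar F_{k+1}$ to degree at most $d_k$, so $\omega_k(G)\ge c-d_k$.
\end{proof}

\subsection{All columns}
Define the \emph{leading monomial} of a polynomial with given column degrees by treating the columns from left to right. In each column $j\ge2$ choose the exponent as above. In column $1$, first maximize the exponent in row $1$, then that in row $2$, and then minimize in rows $n,n-1,\dots$. Leading monomials multiply, and the leading monomial of a minor is its diagonal.

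\begin{prop}\label{leading}
If $F\in X_\mu(o)$ has leading monomial $v^x$, then $x\in P_\mu(o)$ and $x_{22}=\ord_{12}F$.
\end{prop}
\begin{proof}
Let $F^{(j)}$ be the coefficient in $F$ of the first $j$ columns of $v^x$. Lemma \ref{peel} and induction on $j$ give
\[ \delta_k(j)\ge0,\qquad\deg_{D_k}F^{(j-1)}\le\delta_k(j)+x_{k+1,j}.\]
So $x\in\Gamma$. Also $e_jF^{(j-1)}=0$. Lemma \ref{column} now gives \eqref{H2} for $j\ge2$. It also shows that a path from $(k,1)$ to column $n$ costs at least $\omega_k(F^{(1)})$. It remains to treat the first column; let $\xi,\xi'$ be columns $1,2$.

The polynomial $F$ is invariant under adding multiples of column $1$ to the other columns. It is therefore determined by its restriction $\xi_1^{w_1}F'$ to $v_1=(\xi_1,0,\dots,0)$, and $\deg_{\xi_l}F'=w_l-\ord_{1l}F$. Thus
\[ x_{11}=w_1,\qquad x_{21}=w_2-\ord_{12}F,\qquad\deg_{\xi_3}F'\le\delta_2(1)+x_{31}.\]
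Let $Q$ be the coefficient of $\xi_2^{x_{21}}$ in $F'$. Lemma \ref{peel}, applied for each monomial in $\xi$ which occurs in $Q$, gives
\begin{equation}\label{Q}
\deg_{\xi_4}Q\le\delta_3(1)+x_{41},\qquad\deg_{D_3}Q\le\delta_3(1)+x_{21}+x_{41}.
\end{equation}
The bounds on $\deg_{D_k}$ for $k\ge4$, and $\omega_{n-1}\ge o_n$, pass from $F$ to $Q$.

\emph{The inequalities \eqref{H2} for $j=1$.} Lemma \ref{peel} gives $\deg_{e_1}F'\le w_1$. The coefficient in $F'$ of the columns $\ge3$ of $v^x$ is homogeneous in each row. So it is divisible by $\xi'_2$ to the power $x_{22}$, and by $\xi'_3$ to the power $\max(0,x_{32}-\delta_2(1))$. The sum of these powers is at most $w_1$, which is \eqref{H2} for $k=2$. The case $k=1$ is $x_{12}=0$.

For $k\ge3$ let $R$ be the coefficient in $F'$ of the second row of $v^x$. Lemma \ref{peel} gives $\deg_{e_1}R\le w_1+x_{21}-x_{22}$. Apply Lemma \ref{column}(a) to $R$, using (c) and \eqref{Q} when $k=3$. This completes \eqref{H2}. In particular $x_{2j}=0$ for $j>2$, so $x_{22}=\ord_{12}F$.

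\emph{Paths which avoid $(1,0)$.} Apply Lemma \ref{column}(b) to $Q$. If the path leaves $(2,0)$ to the east, take $d_3=\delta_3(1)+x_{21}$ and note that $b_2=0$ for $Q$. If it leaves $(2,0)$ to the southeast, use (c) with $d_3=\delta_3(1)$. In all cases its total cost is at least $o_n$.

\emph{Paths through $(1,0)$.} The highest weight vector $F$ is divisible by $(\det v)^{\mu_n}$. Hence $w_1\ge\mu_n$ and $\omega_2(F^{(1)})\ge\mu_n$, and the path costs at least $\sum\delta_k(1)+\mu_n$. By \eqref{ladder} it suffices to show, with the rows now numbered by their cyclic labels, that
\[ \sum_{i\in\Z/n}\ord_{i,i+1}F\le|\mu|-\mu_1+\mu_n .\]
Division by $\det v$ lowers both sides by $n$. So we may assume that $\mu_n=0$ and $F$ involves only $n-1$ columns. After rescaling its rows, a generic $n\times(n-1)$ matrix has the form $v_i=q_i-q_{i-1}$, where the first coordinates $1/a_i$ of the vectors $q_i$ are distinct and nonzero. Put
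\[ v_i(s)=\frac{a_iq_i}{a_i-s}-\frac{a_{i-1}q_{i-1}}{a_{i-1}-s}.\]
The function $F(v(s))$ is nonzero at $s=0$. At $a_i$ the residues of $v_i$ and $v_{i+1}$ are opposite, so its pole has order at most $w_i+w_{i+1}-\ord_{i,i+1}F$. At infinity all entries are $O(s^{-1})$ and those in the first column are $O(s^{-2})$. So it has a zero there of order at least $|\mu|+\mu_1$. Comparing zeros and poles proves the inequality.
\end{proof}

\section{Brackets}\label{bracketscn}

Fix $x\in\Gamma$ and $r<n$. For $2\le k\le n-1$ the number
\[ x_{k+1,r+1}-\delta_k(r)=x_{k-1,r}-\delta_k(r+1)\]
does not change when units move between columns $r$ and $r+1$ within rows. Let $c_k$ be its positive part, and put $c_k=0$ for other $k$. Define
\begin{align*}
p_k&=x_{kr}-c_{k+1}=\min(x_{kr},\delta_{k+1}(r+1)),\\
q_k&=x_{k,r+1}-c_{k-1}=\min(x_{k,r+1},\delta_{k-1}(r)),
\end{align*}
omitting any undefined $\delta$. For $k=1,\dots,n$ in turn, write $q_k$ closing brackets and then $p_k$ opening brackets. The operator $\hat e_r$ reverses the last unmatched closing bracket, moving one unit of that row from column $r+1$ to column $r$. The operator $\hat f_r$ reverses the first unmatched opening bracket. Both preserve $\Gamma$. They are the operators of \cite{NP}.

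The number of unmatched closing brackets is $\max_k(\kappa_k(r+1)-\kappa_{k-1}(r)+c_k)$. So \eqref{H2} says that $x$ is \emph{highest}, meaning that no $\hat e_r$ applies. Call $x$ \emph{lowest} if no $\hat f_r$ applies. If we replace all $c_k$ by $0$ we get the \emph{standard} operators on nonnegative integer matrices. These form the crystal of a tensor product of symmetric powers of $\C^n$.

\begin{lemma}\label{crystal}
The operators preserve $\vartheta$. There is a map $\Psi$ from $\Gamma$ to nonnegative integer matrices which preserves column sums and numbers of unmatched brackets, and carries $\hat e_r,\hat f_r$ to the standard operators.
\end{lemma}
\begin{proof}
We replace $(\min,+)$ by $(+,\times)$ and work with positive reals, as in \cite{BK,LP}. All maps below are subtraction-free, so identities between them give the corresponding piecewise linear identities.

Let $M(x)$ be the upper bidiagonal matrix with diagonal $x\in\R_+^n$ and superdiagonal $1$. Let $N(d)^{-1}$ be the lower bidiagonal matrix with diagonal $1$ and $(k,k-1)$ entry $-d_k$, where $d_n=0$. Multiplying out shows that
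\begin{equation}\label{swap}
M(x)N(d)=N(\tilde d)M(\tilde x),\qquad\tilde x_k=x_k\frac{1+\tau_{k+1}}{1+\tau_k},\quad\tilde d_k=\tau_k\tilde x_k,
\end{equation}
where $\tau_k=d_k/x_{k-1}$ for $2\le k\le n-1$ and $\tau_k=0$ otherwise. The piecewise linear form of this map preserves nonnegativity, since $\tilde x_k$ and $\tilde d_k$ are each $\min(x_k,d_{k+1})$ plus a positive part. The matrix of path sums in the network is
\[ \mathcal T=N(\delta(1))M(x_{\cdot1})\cdots N(\delta(n))M(x_{\cdot n}).\]
Use \eqref{swap} to move all factors $N$ to the left. The arguments of the resulting factors $M$ are, by definition, the columns of $\Psi(x)$.

For adjacent columns $x,x'$ and a parameter $a$, put
\[ \pi_i=\prod_{l<i}x_l\Big/\prod_{l\le i}x'_l,\qquad\Sigma_k=a^{-1}\sum_{i\le k}\pi_i+\sum_{i>k}\pi_i .\]
The standard operator multiplies $x_k$ by $\Sigma_{k-1}/\Sigma_k$ and divides $x'_k$ by the same factor. The piecewise linear values $a=\pm1$ give the bracket rules, and $\sum\pi_i$ gives minus the number of unmatched closing brackets. This operator multiplies $\prod x_k$ by $a$. It preserves $M(x)M(x')$, whose entries are $x_kx'_k$ and $x_k+x'_{k+1}$. These two properties characterize it: among positive factorizations of that product, all $x_k$ increase with $x_1$.

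Passing a lower unipotent matrix through $M(x)M(x')$ preserves $\prod x_k$ and $\prod x'_k$. By uniqueness of the $LU$ factorization, the new product and the outgoing unipotent matrix depend on $x,x'$ only through $M(x)M(x')$. So this step commutes with the standard operator. It also preserves $\sum\pi_i$, because $\prod x'_k\cdot\sum\pi_i$ is the minor of $M(x)M(x')$ on the first $n-1$ rows and last $n-1$ columns.

Now let $x,x'$ be columns $r,r+1$, and apply \eqref{swap} with $d=\delta(r+1)$. Our operator is defined by the numbers $\pi_i$ of the pair $p_k=x_k(1+\tau_{k+1})$, $q_k=x'_k(1+\tau_{k-1})$. These equal the $\pi_i$ of $(\tilde x,x')$. Our operator fixes every $\tau_k$, so it acts on $(\tilde x,x')$ as the standard one. The only factors of $\mathcal T$ which it changes are the four for columns $r$ and $r+1$. Their product is
\[ N(\delta(r))N(\tilde d)\cdot M(\tilde x)M(x').\]
Since $\delta_k(r)=\tau_kx'_{k+1}$, the off-diagonal entries of $(N(\delta(r))N(\tilde d))^{-1}$ are $-\tau_k(\tilde x_k+x'_{k+1})$ and $\tau_k\tau_{k-1}\tilde x_kx'_k$. These are invariant. Hence $\mathcal T$ is invariant, and so are all columns of $\Psi$ other than $r,r+1$. On those two columns we get the standard operator, by the previous paragraph.
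\end{proof}

Let $\Gamma'\subset\Gamma$ be closed under the operators. The fibers of $\Psi$ in $\Gamma'$ have constant size over each component of the standard crystal. Therefore $|\Gamma'|=\sum m_\mu\dim V_\mu$, where $m_\mu$ counts the highest elements of $\Gamma'$ with column sums $\mu$. The same number counts its lowest elements with column sums $\mu$ reversed.

\begin{proof}[Proof of Theorem \ref{count}]
Proposition \ref{leading} gives $\dim X_\mu(o)\le|P_\mu(o)|$. It also shows that equality for $o_1=0$ implies equality for every $o_1$, since $\ord_{12}F$ can be read from the leading monomial.

First let $o_1=o_n=0$ and $x\in\Gamma$. By \eqref{delta} and K\"onig's theorem, $o_k$ units of row $k-1$ can be matched with units of row $k+1$ in strictly later columns. The resulting chains of units are diagonals of minors. The product of these minors lies in $X(o)$ and has leading monomial $v^x$. Thus
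\[ |\Gamma|\le\dim X(o)=\sum_\mu\dim X_\mu(o)\dim V_\mu\le\sum_\mu|P_\mu(o)|\dim V_\mu=|\Gamma| .\]
So equality holds for $o_1=o_n=0$, and hence whenever $o_n=0$.

Now let $o_1=0$ with $o_n$ arbitrary. Reversing both rows and columns reverses $w$ and $o$, and exchanges highest and lowest elements. By the case just proved, $\dim X_\mu(o)$ is the number of lowest $x\in\Gamma$ with column sums $\mu$ reversed and $x_{n-1,n-1}\ge o_n$. For a lowest $x$, the path going east to $(n-1,n-1)$ and then southeast shows that $\vartheta\le x_{n-1,n-1}$. The set $\{\vartheta\ge o_n\}$ is closed under the operators, so it has equally many highest and lowest elements of the relevant weights. Therefore $|P_\mu(o)|\le\dim X_\mu(o)$.
\end{proof}

\section{Surface tension}\label{tensionscn}

\subsection{Local inequalities}
For arrays $h,y$ on a subset of $\Z^2$, define $z,\kappa,x,\delta$ by the same difference formulas. The \emph{slack} $\sla(h,y)\in\R^7$ at $(k,j)$ has components
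\begin{align*}
\sla_1&=x_{kj}, & \sla_5&=y_k(j)-y_k(j-1)+x_{kj},\\
\sla_2&=\delta_k(j), & \sla_6&=y_{k+1}(j)-y_k(j-1),\\
\sla_3&=\kappa_{k-1}(j)-\kappa_k(j+1), & \sla_7&=y_{k-1}(j-1)-y_k(j-1)+\delta_k(j),\\
\sla_4&=\kappa_{k-1}(j)+\delta_k(j)-\kappa_{k+1}(j+1).
\end{align*}
It is linear and translation invariant, and involves sites at distance at most $2$ in the maximum norm. Changing $h,y$ by at most $\eta$ changes it by at most $8\eta$. We also use
\begin{equation}\label{G}
\begin{gathered}
0\le y_k(j)\le\kappa_k(j+1),\qquad h_{k+1}(j)-h_{k-1}(j-1)\le\ell,\\
y_k(j)+z_k(j)+z_{k+1}(j)\ge0 .
\end{gathered}
\end{equation}

\begin{lemma}\label{local}
(a) Let $h$ be a folded hive, and let $y_k(j)$ be the least cost from $(k,j)$ to column $n$. Then $\sla\ge0$ and \eqref{G} hold at all sites at distance at least $3$ from the sides of the triangle.

(b) Suppose $h_0(0)=0$, and $\sla\ge0$ and \eqref{G} hold at all sites within distance $3$ of the triangle. Then the restriction of $h$ to the triangle is a folded hive.
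\end{lemma}
\begin{proof}
(a) The slacks are nonnegative by the definitions. Going east and using \eqref{H2} gives $y_k(j)\le\sum_{i>j}x_{ki}\le\kappa_k(j+1)$. The second expression in \eqref{G} decreases by a slack $\sla_2$ or $\sla_4$ under the steps $(1,0)$ and $(1,1)$, and equals $h_2(1)$ at $(1,1)$. The third increases by $\sla_5+x_{k+1,j}$ or $\sla_7+x_{k+1,j}$ along east and north edges. It is nonnegative at $(n-1,0)$.

(b) Use a bar for quantities computed after restricting and putting $h_k(j)=h_k(k)$ for $j>k$. For $j<k$ the numbers $x_{kj},\delta_k(j)$ are unchanged. Further,
\[ \bar x_{kk}=\kappa_k(k),\qquad\bar\delta_k(k)=\delta_k(k)+\kappa_{k-2}(k-1),\]
and $\bar\delta_k(j)=\bar\delta_k(k)-\kappa_{k+1}(k+1)$ for $j>k$. The last number is a sum of slacks $\sla_3$ and $\sla_4$. Together with $\kappa\ge0$, this gives \eqref{H1} and \eqref{H2}.

A path must leave the region $j<k$ from some vertex $(k,k-1)$, going east or north. Either edge costs at least $y_k(k-1)$. For the north edge this follows from $\sla_7\ge0$ and $y_{k-1}(k-1)\le\kappa_{k-1}(k)\le\kappa_{k-2}(k-1)$. Along each earlier edge, $y$ decreases by at most the cost. So $\vartheta\ge y_{n-1}(0)$, and \eqref{H3} follows from \eqref{G}.
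\end{proof}

\subsection{Arrays on a torus}
Let $m$ be even and $s:(\Z/m)^2\to\R_{\ge0}^7$. Let $K_m(s)\subset\R^{m^2}$ be the set of $m$-periodic $h$ for which some $m$-periodic $y$ satisfies
\[ |h|,|y|\le m^5,\qquad\sla(h,y)+s\ge0 .\]
A vector $s=(s^+,s^-)\in\R_{\ge0}^{14}$ stands for the function equal to $s^+$ on odd rows and $s^-$ on even rows. Put $\sigma_m(s)=m^{-2}\log\vol K_m(s)$.

By the Brunn-Minkowski inequality, $\log\vol K_m(s)$ is concave in $s$. Averaging over the translations which preserve parity gives
\begin{equation}\label{average}
\vol K_m(s)\le e^{m^2\sigma_m(\bar s)},
\end{equation}
where $\bar s\in\R^{14}$ consists of the averages of $s$ over odd and even rows. The function $\sigma_m$ is nondecreasing, and for an absolute constant $C$,
\begin{equation}\label{bounds}
\sigma_m(\tau s)\ge\sigma_m(s)+\log\tau\quad(0<\tau\le1),\qquad\sigma_m(s)\le C+\log(1+s_1^++s_1^-).
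\end{equation}
For the second bound, note that $h$ is determined, with Jacobian $1$, by its values on one row and one column and by $(m-1)^2$ of the numbers $x_{kj}$. The numbers $x_{kj}+s_1^\pm$ are nonnegative with total $m^2(s_1^++s_1^-)/2$, so they lie in a simplex.

For $s\in(0,\infty)^{14}$ define the \emph{surface tension} $\sigma(s)=\limsup_m\sigma_m(s)$. It is finite, since $K_m(s)$ contains a cube of fixed side length.

\begin{lemma}\label{tile}
Let $s\in(0,\infty)^{14}$, $\eps>0$ and $\eps'=\eps/50$. For large $M$, an $M\times M$ square carries a set of arrays $h$ of volume at least $e^{M^2(\sigma(s)-\eps)}$, each with an array $y$, such that:
\begin{enumerate}
\item[(a)] $h,y$ are bounded independently of $M$, and bounded by $\eps'$ within distance $4$ of the sides;
\item[(b)] $\sla(h,y)+s+\eps\ge0$ for any extension bounded by $\eps'$ outside the square.
\end{enumerate}
\end{lemma}
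\begin{proof}
Choose a large $m$ with $\sigma_m(s)\ge\sigma(s)-\eps/3$. Cover $K_m(s)$ by classes according to the values of $h$ and $y$, to precision $\eps'$, within distance $4$ of the sides of a period cell. There are $e^{O(m\log m)}$ classes, so one class $K'$ has volume at least $e^{m^2(\sigma(s)-2\eps/3)}$. Fix $h^0\in K'$ with its array $y^0$.

On the large square take a function $0\le\chi\le1$ with gradient $O(M^{-1/2})$. Let it be $0$ within distance $4$ of the sides and $1$ beyond distance $\sqrt M$. Then $\sla(\chi h^0,\chi y^0)=\chi\,\sla(h^0,y^0)+o(1)\ge-s-o(1)$.

In each period cell at distance more than $2\sqrt M$ from the sides, substitute an arbitrary element of $K'$ with its $y$. At the other $O(M^{3/2})$ sites perturb $\chi h^0$ by at most $\eps'$. An inequality involving only one substituted cell holds exactly. Any other involves only values within $\eps'$ of $(\chi h^0,\chi y^0)$.
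\end{proof}

For even $M$ these arrays lie in $K_M(s+\eps)$. With \eqref{bounds} this shows that the $\limsup$ defining $\sigma$ is a limit. So $\sigma$ is concave, and therefore continuous.

\subsection{Profiles}\label{profiles}
Let $T=\{(p,q):0\le q\le p\le1\}$. A \emph{profile} $\Phi=(H,Z,Y,\Omega)$ is a quadruple of smooth functions near $T$. Its discretization is
\[ h_k(j)=n^2H\pm\tfrac n2Z,\qquad y_k(j)=nY\pm\tfrac12\Omega,\]
evaluated at $(p,q)=(k/n,j/n)$, with the upper sign for odd $k$. We subtract a constant to make $h_0(0)=0$. By Taylor's formula its slack is $s_\Phi+O(1/n)$, where $s_\Phi$ has components
\begin{equation}\label{slacks}
\begin{aligned}
s_1^\pm&=H_{pq}\pm Z_q, & s_5^\pm&=Y_q+s_1^\pm,\\
s_2^\pm&=-(2\partial_p+\partial_q)(H_p\mp Z), & s_6^\pm&=Y_p+Y_q\mp\Omega,\\
s_3^\pm&=-H_{qq}-s_1^\pm, & s_7^\pm&=-Y_p\mp\Omega+s_2^\pm,\\
s_4^\pm&=s_2^\pm-(2\partial_p+\partial_q)H_q.
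\end{aligned}
\end{equation}
Call $\Phi$ \emph{admissible} if on $T$ we have $s_\Phi>0$ and
\begin{equation}\label{macro}
0<Y<H_q,\qquad2H_p+H_q<1,\qquad Y+2H_p>0 .
\end{equation}
By Lemma \ref{local}(b), its discretization is then a folded hive of level $n$ for large $n$. The boundary, divided by $n$, converges to the functions $\mu(q)=H_q(1,q)$ and
\begin{align*}
\lambda(p/2)&=(H_p+Z)(p,0), & \lambda(1-p/2)&=-(H_p-Z+H_q)(p,p),\\
\nu(p/2)&=(H_p+Z+H_q)(p,p), & \nu(1-p/2)&=-(H_p-Z)(p,0).
\end{align*}
Subtracting their means from $\lambda,\mu,\nu$ gives a point $\partial\Phi\in\A^3$. Define
\[ S(\alpha,\beta,\gamma)=\lim_{r\to0}\ \sup\Big\{\int_T\sigma(s_\Phi):\ \Phi\text{ admissible},\ \|\partial\Phi-(\alpha,\beta,\gamma)\|<r\Big\}.\]
This function is concave and upper semicontinuous. Since $H_q$ decreases along the diagonal, $\int_TH_{pq}\le\mu(0)-\mu(1)\le1$. So $S$ is bounded above, by \eqref{bounds}.

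\begin{ex}\label{reference}
Let $\Phi_*$ have $H=\frac q2+\frac1{100}(pq-2p^2-2q^2)$, $Y=\frac14+\frac p{100}$ and $Z=\Omega=0$. Its slacks are $\frac1{100}(1,7,3,9,1,1,6)$ for both signs, and it is admissible. Its three boundary functions decrease with slope at least $\frac1{100}$ and have oscillation at most $\frac12$.
\end{ex}

\section{Large deviations}\label{ldpscn}

We now use level $\ell=n$, so that $n^{-2}\log C_n\to c_0$. The class of a Haar matrix has density proportional to $\Delta^2$, with normalizing constant $e^{O(n\log n)}$. By Proposition \ref{density}, the probability that the spectra of $A,B,AB$ lie in a set $\mathcal U\subset\A^3$ is
\begin{equation}\label{prob}
e^{c_0n^2+o(n^2)}\int\Delta(\lambda)\Delta(\mu)\Delta(\nu)\,dh .
\end{equation}
The integral is over folded hives with $([\lambda],[\mu],[\nu])\in\mathcal U$, $\bar\lambda\in[0,1]$ and $\bar\mu\in[n,n+1]$. With any other unit intervals for $\bar\lambda$ and $\bar\mu$, it is still a lower bound. Theorem \ref{joint} follows from the two estimates below.

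\subsection{Lower bound}
Let $\Phi$ be admissible. Choose a small $\eps>0$, and then disjoint small squares $Q$ inside $T$ which cover all but an area $\eps$. Apply Lemma \ref{tile} in each $nQ$, with $s=\min_Qs_\Phi-2\eps$ taken componentwise. Add the resulting arrays to the discretization of $\Phi$. At the other sites of the triangle, except $(0,0)$, perturb $h$ by at most $\eps'$.

The slacks stay nonnegative. The inequalities \eqref{G} had a margin of order $n$, and the perturbation is bounded. So Lemma \ref{local}(b) gives a set of folded hives of volume at least
\[ \exp\Big(n^2\Big(\int_T\sigma(s_\Phi)-o_\eps(1)\Big)\Big).\]
Their boundary entries are within $2\eps'$ of those of the discretization.

Apply this to $\Phi_\theta=(1-\theta)\Phi+\theta\Phi_*$. For small $\eps$, all cyclic gaps in $\lambda,\mu,\nu$ are at least a constant times $\theta$. By dominated convergence, the three factors $n^{-2}\log\Delta$ tend to the values of $E$ on $\partial\Phi_\theta$. Now let $\partial\Phi\to(\alpha,\beta,\gamma)$ with $\int\sigma(s_\Phi)\to S(\alpha,\beta,\gamma)$. By dominated convergence again, the first of these values tends to
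\[ E((1-\theta)\alpha+\theta\alpha_*)\ge(1-\theta)E(\alpha)+\theta E(\alpha_*),\]
where $\alpha_*$ is the first component of $\partial\Phi_*$. The other two are similar. Also $\sigma(s_{\Phi_\theta})\ge\sigma(s_\Phi)+\log(1-\theta)$. Letting $\theta\to0$ gives the lower bound in Theorem \ref{joint}.

\subsection{Upper bound}
Truncating the logarithm shows that, as the spectrum of $[\lambda]$ tends to $\alpha$, we have $\limsup n^{-2}\log\Delta(\lambda)\le E(\alpha)$. So it suffices to bound the volume in \eqref{prob}.

\begin{prop}
Let $V_n$ be the volume of the domain of \eqref{prob} when $\mathcal U$ is a ball of radius $r$. Suppose $L=\limsup n^{-2}\log V_n>-\infty$. Then some admissible $\Phi$ has $\partial\Phi$ within $2r$ of the center and $\int_T\sigma(s_\Phi)\ge L-r$.
\end{prop}
\begin{proof}
Fix small $\theta$ and $\eta$, and put $\eps=\theta/200$. Give each hive the array $y$ of Lemma \ref{local}(a). Then $z,\kappa,y=O(n)$ and $h=O(n^2)$.

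\emph{Cutting into boxes.} Let $m$ be an even integer near $\sqrt n$. The \emph{boxes} are the squares of the $m$-grid which lie in the triangle at distance at least $3$ from its sides. Mark the sites which are in no box, or within distance $4$ of the sides of a box. There are $O(n^{3/2})$ of them. Classify hives by the values of $h$ and $y$ at marked sites, to precision $\eps/50$. There are $e^{o(n^2)}$ classes. Take one of largest volume, and a member $(h^0,y^0)$.

Let $(h,y)$ be any other member. Restrict $(h-h^0,y-y^0)$ to a box $b$ and extend it periodically. The result shows that $(h-h^0)|_b\in K_m(s_b+\eps)$, where $s_b$ is the slack of $(h^0,y^0)$ on $b$. Indeed, an inequality within the box holds exactly, and one which wraps around involves only marked sites. Let $\bar s_n$ be the step function on $T$ equal to $\bar s_b$ on each rescaled box. By \eqref{average},
\begin{equation}\label{boxes}
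n^{-2}\log V_n\le\int\sigma_m(\bar s_n+\eps)+o(1),
\end{equation}
the integral being over the boxes.

\emph{A weak limit.} Each slack of $(h^0,y^0)$ is a sum of differences of the arrays $z,\kappa,y$. These telescope, so the total slack is $O(n^2)$. Pass to a subsequence realizing $L$ along which:
\begin{itemize}
\item $h^0/n^2$ converges uniformly to $H$, and the boundary divided by $n$ converges in $L^1$;
\item $z/n$, $\kappa/n$ and $y/n$ converge weakly on the rows of each parity;
\item $\bar s_n$ converges weakly to a vector $s$ of nonnegative measures on the interior of $T$.
\end{itemize}
Since $\sla_1$ and $\sla_6$ have bounded average, the limits of $\kappa/n$ and $y/n$ do not depend on parity. Call them $H_q$ and $Y$. The limits of $z/n$ have the form $H_p\pm Z$, and those of $\sla_6$ have the form $Y_p+Y_q\mp\Omega$. This defines $Z$ and $\Omega$. Summation by parts shows that $s$ is given by \eqref{slacks} in the sense of distributions. By \eqref{G}, the inequalities \eqref{macro} hold in the weak, nonstrict sense.

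\emph{Smoothing.} Let $\varphi$ be a smooth even probability density supported in a disc of radius $\eta$. Let $T'$ be the set of points of $T$ at distance at least $2\eta$ from its sides. It is a copy of $T$ scaled by $\tau=1-O(\eta)$. Split the integral in \eqref{boxes} with the weights $\varphi*1_{T'}$ and $1-\varphi*1_{T'}$. The second weight lives on an area $O(\eta)$. By \eqref{bounds} and Cauchy-Schwarz it contributes at most $O(\sqrt\eta)$. By Jensen's inequality the first contributes at most $\int_{T'}\sigma_m(\varphi*\bar s_n+\eps)$. Since $\varphi*\bar s_n\to\varphi*s$ uniformly on $T'$, monotonicity and Fatou's lemma give
\begin{equation}\label{smooth}
L\le\int_{T'}\sigma(\varphi*s+2\eps)+O(\sqrt\eta).
\end{equation}

Convolve $(\tau^{-1}H,Z,Y,\tau\Omega)$ with $\varphi$ and pull it back by the homothety $T\to T'$. The resulting profile $\Phi'$ has slack $\tau\,\varphi*s$ and satisfies \eqref{macro} nonstrictly. Then $\Phi=(1-\theta)\Phi'+\theta\Phi_*$ is admissible, and its slack is at least $(1-\theta)\tau(\varphi*s+2\eps)$. By \eqref{bounds} and \eqref{smooth}, $\int_T\sigma(s_\Phi)\ge L-r$ when $\theta$ and $\eta$ are small.

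\emph{The boundary.} In a folded hive, $z_k(j)$ increases with $j$, the difference $h_k(j)-h_{k-1}(j-1)$ decreases with $j\le k$, and $\kappa_k(j)$ increases with $k$. These arrays give the boundary data on the sides $j=0$, $j=k$ and $k=n$ respectively. Move from one of these sides to a parallel line at distance $d$. The changes in the corresponding array all have one sign, and their sum telescopes to differences of $h$ of size $O(dn)$. Also, shifting a bounded monotone function by $\eta$ changes it by $O(\eta)$ in $L^1$. Hence $\partial\Phi$ is within $O(\eta+\theta)$ of the limiting boundary, which lies in the closure of $\mathcal U$.
\end{proof}

Letting $r\to0$ completes the proof of Theorem \ref{joint}.

\subsection{Prescribed eigenvalues}\label{lastscn}

\begin{proof}[Proof of Theorem \ref{main}]
Multiplying by scalars $1+O(1/n)$, we may assume that $A_n,B_n\in\SU(n)$.

We use the following coupling. Suppose the spectra of $A,B$ are within $\eps$ of those of $A',B'$. Diagonalize all four with their eigenvalues in order. For every unitary $U$, the squared Hilbert-Schmidt distance between $AUBU^{-1}$ and $A'UB'U^{-1}$ is then $O(\eps n)$. By the Hoffman-Wielandt inequality and compactness of $\A$, the spectra of these products differ by an amount which tends to $0$ with $\eps$, uniformly in $n$ and $U$.

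Let $q_n(r)$ be the probability that the spectrum of $A_nU_nB_nU_n^{-1}$ is within $r$ of $\gamma$. Condition independent Haar matrices $A,B$ to have spectra within $\eps$ of $\alpha,\beta$. For small $\eps$ and large $n$, the coupling shows that the spectrum of $AB$ is within $r$ of $\gamma$ with conditional probability between $q_n(r/2)$ and $q_n(2r)$.

The spectrum of a Haar matrix in $\mathrm U(n)$ satisfies an LDP with rate $-2E$ \cite{HP}. The same holds in $\SU(n)$, again after multiplying by a scalar $1+O(1/n)$. If $E(\alpha)$ and $E(\beta)$ are finite, we divide the estimate of Theorem \ref{joint} by the probability of the conditioning event. Letting $\eps\to0$ and then $r\to0$ gives the LDP with the stated rate, which is convex.

In general put $\alpha^\eps(u)=(1-\eps)\alpha(u)+\eps(\frac12-u)$, and likewise for $\beta$. Then $E(\alpha^\eps)$ and $E(\beta^\eps)$ are finite. Let $J_\eps(\gamma,r)$ be the infimum of $I_{\alpha^\eps,\beta^\eps}$ over the closed ball of radius $r$ about $\gamma$. For small $\eps$ the coupling gives
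\[ \limsup_nn^{-2}\log q_n(r)\le-J_\eps(\gamma,2r)\le\liminf_nn^{-2}\log q_n(4r).\]
So the LDP holds with rate $I_{\alpha,\beta}(\gamma)=\sup_r\limsup_{\eps\to0}J_\eps(\gamma,r)$. Each $J_\eps(\cdot,r)$ is convex, and hence so is this rate.
\end{proof}

Finally, take $k$ independently Haar conjugated factors whose spectra converge to $\alpha_1,\dots,\alpha_k$. Condition successively on the spectra of the partial products. By the same coupling, each conditional probability is governed by Theorem \ref{main}. These spectra $\gamma_2,\dots,\gamma_k$ therefore satisfy a joint LDP with rate
\[ \sum_{i=2}^kI_{\gamma_{i-1},\alpha_i}(\gamma_i),\qquad\gamma_1=\alpha_1 .\]
Minimizing over $\gamma_2,\dots,\gamma_{k-1}$ gives the rate for the whole product. This is the case of a sphere with $k+1$ holes.

\end{document}
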